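\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title[The Muskat problem below the sharp slope threshold]{Global solutions of the Muskat problem below the sharp threshold for the slope maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stable 3D Muskat problem has a unique global solution, smooth for positive times, for every Lipschitz initial interface with slope less than $\sqrt{3/2}$. The previous bound was $1/\sqrt5$, and we need no growth condition. More generally, we show that in each dimension $d$ the maximum principle for the slope has a sharp threshold $L_d$, and that every interface with slope below $L_d$ generates a global smooth solution. This solution is unique if the initial gradient is uniformly continuous. In two dimensions, $L_2=2.98\ldots$.
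\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem describes two immiscible, incompressible fluids in a porous medium. For equal viscosities and in suitable units, the density, velocity and pressure in $\R^d$ obey
\[
\partial_t\varrho+u\cdot\nabla\varrho=0,\qquad u=-\nabla P-\varrho e_d,\qquad \operatorname{div}u=0,
\]
where $\varrho$ takes two values. In the stable regime the heavier fluid lies under a graph $x_d=f(t,x)$, with $x\in\R^n$ and $n=d-1$. After a rescaling of time the system reduces to (see \cite{CG07})
\begin{equation}\label{e:muskat}
\partial_t f=\mathrm{p.v.}\int_{\R^n}\frac{\delta_hf-h\cdot\nabla f}{(|h|^2+(\delta_hf)^2)^{d/2}}\,dh,\qquad \delta_hf(x)=f(x+h)-f(x).
\end{equation}
The linearization at a flat interface is the half-heat equation. The scaling $\lambda^{-1}f(\lambda t,\lambda x)$ preserves both \eqref{e:muskat} and the \emph{slope} $\|\nabla f\|_\infty$.

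The equation is locally wellposed in subcritical Sobolev spaces \cite{CG07,NP,MP}, for $C^1$ data \cite{CNX}, and for certain Lipschitz data \cite{XCCHN}. Steep interfaces can turn over in finite time \cite{CCFGL}, so one asks which slopes guarantee global regularity.

In 2D, slopes below $1$ obey a maximum principle \cite{CG09} and give global weak solutions \cite{CCGS}. A uniformly continuous gradient prevents blowup \cite{CGSV}, and Cameron \cite{Cam19} proved global regularity when $(\sup f_0')(\sup -f_0')<1$. In 3D, global weak solutions were built in \cite{CCGRS} for slopes below $1/3$. Cameron \cite{Cam20} then proved global wellposedness when $\|\nabla f_0\|_\infty<1/\sqrt5$ and
\begin{equation}\label{e:growth}
\sup_{|h|\le R}\|\delta_hf_0\|_\infty\le\Omega(R),\qquad \int_1^\infty\frac{\Omega(R)}{R^2}\,dR<\infty .
\end{equation}
To our knowledge this is the best 3D result under a condition on the size of the slope. Larger slopes are allowed in \cite{GL,AN}, at the price of a small $\dot H^2$ norm. The constant $1/\sqrt5$ is where the kernel of the linearized equation starts to change sign and the comparison principle of \cite{Cam20} is lost. Our results do not need a positive kernel.

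We also drop \eqref{e:growth}. The integral in \eqref{e:muskat} may then diverge at infinity, as it does for $f=(1+|x|^2)^{1/2}$, but the divergence is only a rigid translation. Put
\[
V_R[f](x)=\mathrm{p.v.}\int_{|h|<R}\frac{(h,\delta_hf(x))}{(|h|^2+(\delta_hf(x))^2)^{d/2}}\,dh\in\R^d,
\]
and let $c_R[f_0]$ be the same integral over $1<|h|<R$, for $f=f_0$ and $x=0$. A \emph{normalization} for $f_0$ is a function $R\mapsto c_R\in\R^d$ such that $c_R-c_R[f_0]$ converges as $R\to\infty$. We fix one and solve
\begin{equation}\label{e:ren}
\partial_tf=(-\nabla f,1)\cdot V[f],\qquad V[f]=\lim_{R\to\infty}\big(V_R[f]-c_R\big).
\end{equation}
Adding a constant $(c',c_d)$ to $c_R$ replaces $f$ by $f(t,x+tc')-tc_d$. Under \eqref{e:growth} we may take $c_R=0$, and then \eqref{e:ren} is exactly \eqref{e:muskat}. Write $\jb{x}=(1+|x|^2)^{1/2}$ and $\|u\|_{(\nu)}=\sup|u(x)|/\jb{x}^\nu$.

\begin{definition}
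A \emph{classical solution} with data $f_0$ is a function $f\in C^1((0,\infty)\times\R^n)$ that satisfies \eqref{e:ren} pointwise and has the following properties: $\nabla f$ is bounded, $\|D^2f(t)\|_\infty$ is locally bounded on $(0,\infty)$, and $t\mapsto f(t)-f_0$ is continuous on $[0,\infty)$ for $\|\cdot\|_{(1/2)}$ and vanishes at $t=0$. Its slope is $\sup_t\|\nabla f(t)\|_\infty$.
\end{definition}

Set $\Lambda_3=\sqrt{3/2}$, and $\Lambda_d=\sqrt{3/(2d-3)}$ for $d\neq3$.

\begin{theorem}\label{t:main}
Let $d\ge2$ and $\|\nabla f_0\|_\infty\le L<\Lambda_d$. In 3D this means $L<\sqrt{3/2}$. Then there is a unique classical solution $f$ with data $f_0$ and slope less than $\Lambda_d$. It is smooth for $t>0$, and
\begin{equation}\label{e:bounds}
\|\nabla f(t)\|_\infty\le L,\qquad \|D^mf(t)\|_\infty\le C(m,L,d)\,t^{1-m}\qquad(t>0,\ m\ge2).
\end{equation}
If $\|\nabla g_0\|_\infty\le L$ and $f_0-g_0$ is bounded, then the two solutions, taken with the same normalization, satisfy
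\begin{equation}\label{e:stab}
\|f(t)-g(t)\|_\infty\le C_*\|f_0-g_0\|_\infty,\qquad C_*=(1-L^2/\Lambda_d^2)^{-1/2}.
\end{equation}
If \eqref{e:growth} holds and $c_R=0$, then $f(t)$ satisfies \eqref{e:growth} with $C_*\Omega$ in place of $\Omega$, and $f(t)\to f_0$ uniformly as $t\to0$.
\end{theorem}

Existence and regularity hold in a range that is optimal for the maximum principle.

\begin{theorem}\label{t:sharp}
For each $d\ge2$ there is a number $L_d$ with the following properties.
\begin{enumerate}
\item If $\|\nabla f_0\|_\infty\le L<L_d$, there is a classical solution with data $f_0$ that is smooth for $t>0$ and satisfies \eqref{e:bounds}. If $\nabla f_0$ is uniformly continuous, it is the only classical solution with slope less than $L_d$.
\item For every $L>L_d$ there is $f_0\in C_c^\infty(\R^n)$ with $\|\nabla f_0\|_\infty=L$ whose solution has $\|\nabla f(t)\|_\infty>L$ for all small $t>0$.
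\item $\Lambda_d\le L_d\le L_2$, and
\[
L_2=\tan\Big(\tfrac32\arccos\big(\tfrac12+\sin\tfrac{\pi}{18}\big)\Big)=2.98\ldots
\]
\end{enumerate}
\end{theorem}

Several questions remain. For $d\ge3$ we characterize $L_d$ variationally but do not compute it. We do not prove uniqueness for merely Lipschitz data with slope in $[\Lambda_d,L_d)$, and we do not treat slope exactly $L_d$. Part (2) says that the maximum principle fails above $L_d$, not that a singularity forms. Finally, \eqref{e:stab} replaces the comparison principle of \cite{Cam20}, so growth bounds propagate only up to the factor $C_*$.

\subsection{Proof outline}
At a point of maximal slope $\ell$, the time derivative of the slope is $-\ell I_\ell$ for an explicit functional $I_\ell$ of the interface. We define $L_d$ by the condition $I_\ell\ge0$. We then apply Lorentz transformations to the graph and vary $\ell$ at the same time. As a function of these parameters, $I_\ell$ is harmonic on hyperbolic space, up to a positive factor. By Harnack's inequality, nonnegativity at one slope implies coercivity at all smaller slopes. This is why the threshold is sharp.

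Coercivity gives a dichotomy: as we zoom in, either the slope drops or the interface becomes flat. Such dichotomies are familiar from $p$-Laplace equations; see for instance \cite{JS}. As in \cite{CaV}, we zoom along a trajectory of the mollified drift. Flatness then improves, in the manner of Savin \cite{Sav}. This step works for any slope, because \eqref{e:muskat} is uniformly parabolic on Lipschitz graphs, a fact also used in \cite{Cam20b}. Compactness comes from doubling variables \cite{IL}, and higher derivatives are controlled by the nonlinear lower bounds of \cite{CV,CGSV}.

For uniqueness, we show that below $\Lambda_d$ the maximum principle extends to $|\nabla f|^2+\varphi^2$, where $\varphi$ is any solution of the linearized equation.

\subsection{Organization of the paper}
Section \ref{s:max} studies the threshold. Sections \ref{s:flat} and \ref{s:improve} prove a $C^{1,1/4}$ estimate. Section \ref{s:higher} gives higher regularity and global existence for smooth data. Section \ref{s:stab} compares two solutions, and Section \ref{s:exist} proves the theorems.

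\subsection{Notation}
Constants $c,C>0$ depend on $d$ and the slope bound $L$, unless stated otherwise. We write $f_e=e\cdot\nabla f$ and
\begin{gather*}
\theta=\frac h{|h|},\qquad s=\frac{\delta_hf(x)}{|h|},\qquad a=\theta\cdot\nabla f(x),\qquad w(s)=(1+s^2)^{-d/2},\\
k(x,h)=w(s)|h|^{-d},\qquad K(s,a)=w(s)+(s-a)w'(s).
\end{gather*}
Thus the integrand of \eqref{e:muskat} is $(s-a)w(s)|h|^{-n}$. Its linearization is
\begin{equation}\label{e:lin}
\mathcal L_f\varphi=\mathrm{p.v.}\int\big(K(s,a)\,\delta_h\varphi-w(s)\,h\cdot\nabla\varphi\big)\frac{dh}{|h|^d},
\end{equation}
and $\partial_tf_e=\mathcal L_ff_e$. Note that $K\ge w(L)/2$ when $|s-a|$ is small.

A \emph{regular solution} is a solution of \eqref{e:muskat} that is $C^1$ in time with values in $H^m(\R^n)$ for every $m$. Local existence is recalled in Lemma \ref{l:local}.

The drift $b_r(t,x)$ consists of the first $n$ components of $V[f]-V_r[f]$. For regular solutions, $b_r=\mathrm{p.v.}\int_{|h|>r}hk\,dh$. Since $|\delta_hf(x)-\delta_hf(x')|\le2L\min(|h|,|x-x'|)$, we have
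\begin{equation}\label{e:drift}
|b_r(t,x)-b_r(t,x')|\le C\log\Big(1+\frac{|x-x'|}r\Big),\qquad |b_r-b_{r'}|\le C\Big|\log\frac r{r'}\Big|.
\end{equation}
We also use this inequality for $|h|>1$ in $V[f]$, and pair $h$ with $-h$ for $|h|<1$. For $c_R=c_R[f_0]$ this gives
\begin{equation}\label{e:V}
|V[f](x)|\le C\big(\log(2+\|D^2f\|_\infty)+\log(2+|x|)+\|f-f_0\|_{(1/2)}\big).
\end{equation}
Finally, if $m(t)=\max_xF(t,x)$ is locally Lipschitz, then for a.e.\ $t$ we have $m'(t)=\partial_tF(t,x)$ at every maximizer $x$. We use this without comment.

\section{Maximum principle for $\nabla f$}\label{s:max}

\subsection{The threshold}
Let $\mathcal G$ be the set of $1$-Lipschitz functions $g$ on $\R^n$ with $g(0)=0$ and $D[g]<\infty$, where
\[
D[g]=\int(1-\partial_1g)\frac{dh}{|h|^d},\qquad I_\ell[g]=\int(1-\partial_1g)\,K\Big(\frac{\ell g}{|h|},\ell\theta_1\Big)\frac{dh}{|h|^d}.
\]
Suppose $f$ is regular and $|\nabla f(t,\cdot)|$ attains its maximum $\ell>0$ at $x$. Rotate so that $\nabla f(x)=\ell e_1$. Then $\nabla f_{e_1}(x)=0$, so \eqref{e:lin} gives
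\begin{equation}\label{e:atmax}
\partial_tf_{e_1}(t,x)=-\ell I_\ell[g],\qquad g(h)=\ell^{-1}\delta_hf(x)\in\mathcal G.
\end{equation}
Call $\ell$ \emph{admissible} if $I_\ell\ge0$ on $\mathcal G$. We define $L_d$ as the supremum of the admissible numbers.

\begin{proposition}\label{p:coercive}
If $L<L_d$, there is $c_0>0$ such that $I_\ell[g]\ge c_0D[g]$ for all $\ell\in[0,L]$ and $g\in\mathcal G$.
\end{proposition}

\begin{proof}
Fix an admissible $\ell_0>L$. For $X=(h,z)\in\R^d$ put
\[
U=\tfrac12(h_1+z),\quad v=h_1-z,\quad y=(h_2,\dots,h_n),\quad N(X)=|h|^2-z^2=2Uv+|y|^2.
\]
Let $\mu_g$ be the measure $(1-\partial_1g)\,dh$, carried to the graph of $g$. On the graph $v$ is nondecreasing in $h_1$. Hence $\mu_g(S)$ is the Lebesgue measure of the projection of $S$ to the variables $(v,y)$. We have $I_\ell[g]=\int\mathcal K_\ell\,d\mu_g$, where
\begin{equation}\label{e:calK}
\mathcal K_\ell(X)=Q^{-d/2}+d\,\ell^2zv\,Q^{-d/2-1},\qquad Q=|h|^2+\ell^2z^2=N+(1+\ell^2)z^2.
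\end{equation}

\emph{Step 1: approximation.} For $0<\tau<1/2$ and $v=h_1-g$, set
\[
v_\tau=(1-\tau)\operatorname{sgn}(v)(|v|-\tau)_+,\qquad g_\tau=h_1-v_\tau .
\]
Then $g_\tau=h_1$ near $0$. Almost everywhere, $\nabla g_\tau=e_1$ on $\{|v|\le\tau\}$ and $\nabla g_\tau=\tau e_1+(1-\tau)\nabla g$ elsewhere. So $g_\tau\in\mathcal G$. Since $\partial_1v=0$ a.e.\ on $\{v=0\}$, dominated convergence gives $D[g_\tau]\to D[g]$ and $I_\ell[g_\tau]\to I_\ell[g]$ as $\tau\to0$.

Where $v>\tau$, the bound $v\le|h|+h_1$ shows that on the graph of $g_\tau$
\[
N=(|h|-h_1+v_\tau)(|h|+h_1-v_\tau)\ge\tau(|h|-h_1+v_\tau)(|h|+h_1+\tfrac12)\ge\tau(|y|^2+v_\tau^2+\tfrac12|v_\tau|).
\]
The case $v<-\tau$ is symmetric. Integrating in $(v_\tau,y)$, we may therefore assume that $\mu_g$ is supported away from $0$ and that
\begin{equation}\label{e:Nint}
\int N^{-d/2+\eps}\,d\mu_g<\infty\qquad(0<\eps<1/2).
\end{equation}

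\emph{Step 2: a harmonic function.} For $\lambda>0$ and $\xi\in\R^{d-2}$, the linear map
\[
A:(U,v,y)\mapsto\big(\lambda^{-1}(U+\xi\cdot y-\tfrac12|\xi|^2v),\ \lambda v,\ y-\xi v\big)
\]
preserves $N$. Graphs of $1$-Lipschitz functions are the maximal sets on which $N(X-X')\ge0$ for all pairs. So $A$ maps the graph of $g$ onto the graph of a $1$-Lipschitz function $g^A$. It multiplies the measure $dv\,dy$ by $\lambda$. Hence $g^A\in\mathcal G$ and
\begin{equation}\label{e:lorentz}
\int\mathcal K_\ell(AX)\,d\mu_g(X)=\lambda^{-1}I_\ell[g^A].
\end{equation}

Consider hyperbolic space $\mathbb H^d=\{(\xi,\zeta,\rho):\xi\in\R^{d-2},\ \zeta\in\R,\ \rho>0\}$, with Laplacian
\[
\Delta=\rho^2(\Delta_\xi+\partial_\zeta^2+\partial_\rho^2)-(d-2)\rho\,\partial_\rho .
\]
Regard $\ell=\zeta/\rho$ and $\lambda=(\zeta^2+\rho^2)^{1/2}$ as functions on $\mathbb H^d$. For fixed $X$ let
\[
Z=\rho^{-1}\big(U+\xi\cdot y-\tfrac12(|\xi|^2+\zeta^2+\rho^2)v\big).
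\]
The height of $AX$ is $\rho Z/\lambda$, so $Q(AX)=N+Z^2$. Since $\partial_\zeta Z=-\ell v$, \eqref{e:calK} becomes
\[
\rho^{-1}\mathcal K_\ell(AX)=\partial_\zeta\big(\ell F(Z)\big),\qquad F(Z)=(N+Z^2)^{-d/2}.
\]
Direct computation in the hyperbolic metric gives
\begin{equation}\label{e:hyp}
\Delta Z=dZ,\quad \Delta\ell=d\ell,\quad |\nabla Z|^2=N+Z^2,\quad |\nabla\ell|^2=1+\ell^2,\quad \nabla\ell\cdot\nabla Z=\ell Z.
\end{equation}
Thus $\Delta(\ell F)=\ell\,[(N+Z^2)F''+(d+2)ZF'+dF]=0$. As $\partial_\zeta$ commutes with $\Delta$, the function
\[
\mathcal H(\xi,\zeta,\rho)=\rho^{-1}\int\mathcal K_\ell(AX)\,d\mu_g(X)
\]
is harmonic. Here we used that the integrand is $O(|X|^{-d})$, locally uniformly on $\mathbb H^d$. By \eqref{e:lorentz} and $\mathcal K_{-\ell}=\mathcal K_\ell$, we have $\mathcal H\ge0$ on the boundary of the wedge $\mathcal W=\{|\ell|<\ell_0\}$.

\emph{Step 3: positivity in the wedge.} Let $u_1=1/\rho$, $u_2=(|\xi|^2+\zeta^2+\rho^2)/\rho$ and $\omega=u_1+u_2$. The sublevel sets of $\omega$ are compact. In $\mathcal W$ we have $\|A^{-1}\|\le C\omega$ and $|\mathcal K_\ell(AX)|\le CQ(AX)^{-d/2}$. Also $Q(AX)\ge\max(N,c\omega^{-2}|X|^2)$. So \eqref{e:Nint} gives
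\[
|\mathcal H|\le C_{g,\eps}\,\omega^{1+2\eps}\quad\text{in }\mathcal W,\qquad 0<\eps<1/2.
\]
Each $u_i$ is a function $Z$ with $N=0$. By \eqref{e:hyp}, $u_i^\kappa\Phi(\ell)$ is harmonic when
\[
(1+\ell^2)\Phi''+(d+2\kappa)\ell\Phi'+\kappa(\kappa+d-1)\Phi=0,\qquad\Phi(0)=1,\quad\Phi'(0)=0.
\]
For $\kappa=1$ the solution is $w(\ell)>0$. So $\Phi>0$ on $[-\ell_0,\ell_0]$ for some $\kappa>1$. Then $\Psi=(u_1^\kappa+u_2^\kappa)\Phi$ is harmonic and comparable to $\omega^\kappa$ in $\mathcal W$. Choosing $2\eps<\kappa-1$, we see that $\mathcal H=o(\Psi)$ at infinity. The maximum principle gives $\mathcal H+\sigma\Psi\ge0$ in $\mathcal W$ for every $\sigma>0$. Hence $\mathcal H\ge0$ in $\mathcal W$.

On the compact arc $\{\xi=0,\ \lambda=1,\ 0\le\ell\le L\}\subset\mathcal W$ we have $\mathcal H=(1+\ell^2)^{1/2}I_\ell[g]$, and $I_0[g]=D[g]$. Harnack's inequality finishes the proof, with a constant independent of $g$.
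\end{proof}

We shall approximate $L$-Lipschitz functions by
\begin{equation}\label{e:Pi}
\Pi_jg=\eta_j*\max\big(-\zeta_j,\min(g,\zeta_j)\big),\qquad\zeta_j=(j-L|x|)_+,
\end{equation}
where $\eta_j$ is an even mollifier at scale $1/j$. Then $\Pi_jg\in C_c^\infty$ is $L$-Lipschitz, $\Pi_jg\to g$ locally uniformly, and $\nabla\Pi_jg\to\nabla g$ a.e. Moreover $\Pi_j$ does not increase $L^\infty$ distances.

\begin{corollary}\label{c:max}
If a regular solution has initial slope less than $L_d$, then $\|\nabla f(t)\|_\infty$ is nonincreasing. Moreover, part (2) of Theorem \ref{t:sharp} holds.
\end{corollary}

\begin{proof}
The first claim follows from \eqref{e:atmax} and Proposition \ref{p:coercive}. If $L>L_d$, there is $g\in\mathcal G$ with $I_L[g]<0$. By Step 1 above we may assume $g=h_1$ near $0$. For large $j$, the function $f_0=\Pi_j(Lg)$ equals $Lx_1$ near $0$, and $I_L[f_0/L]<0$ by dominated convergence. By \eqref{e:atmax}, $\partial_tf_{e_1}(0,0)>0$.
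\end{proof}

\subsection{An inequality along rays}
The next lemma gives the lower bound for $L_d$. It allows vectors with extra components, which is what Section \ref{s:stab} needs.

\begin{lemma}\label{l:ray}
Let $p,\theta$ be vectors in some Euclidean space, with $|p|\le\Lambda_d$ and $|\theta|=1$. Let $q(r)$, $r>0$, be measurable with $|q|\le|p|$. Put
\[
E=p\cdot(p-q),\qquad a=p\cdot\theta,\qquad s(r)=\frac1r\int_0^rq\cdot\theta .
\]
If $\int_0^\infty E\,r^{-2}dr<\infty$, then $\int_0^\infty E\,K(s,a)\,r^{-2}dr\ge0$. In particular, $L_d\ge\Lambda_d$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_d$. Appending the coordinate $(\Lambda^2-|p|^2)^{1/2}$ to $p$ and $q$ does not change $E$, $a$ or $s$. So we may assume $|p|=\Lambda$. Let $\gamma=1/4$ if $d=3$, and $\gamma=0$ otherwise. For $|s|\le\Lambda$ define
\[
P(s)=\tfrac23(\Lambda^2-\gamma s^2),\qquad M(s)=\frac{\Lambda^2w(s)}{P(s)},\qquad W(s)=(a-s)^2M(s).
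\]
We claim that
\begin{equation}\label{e:calib}
S:=\Lambda^2K+W+sW'\ge\Lambda\,|Kp+W'\theta|.
\end{equation}
Since $rs'=q\cdot\theta-s$, this implies
\[
EK\ge W'(s)(q\cdot\theta-s)-W(s)=r^2\frac d{dr}\frac{W(s(r))}r .
\]
Now $W/r\to0$ at infinity. It also tends to $0$ at $r=0$, because $|p-q|^2\le2E$ gives $(a-s)^2\le2r\int_0^rE\rho^{-2}d\rho$. So the lemma follows from \eqref{e:calib}. Applying it on almost every ray with $p=\Lambda e_1$ and $q=\Lambda\nabla g$ shows that $\Lambda$ is admissible.

To prove \eqref{e:calib}, put $u=a-s$, $\alpha=2M-uM'$, $\beta=uM$ and $z=s^2$. Then
\[
W=u\beta,\qquad W'=-u\alpha,\qquad M=\frac\alpha2+\frac{M'}{2M}\beta,\qquad \Lambda^2K=P\Big(M-\frac{w'}w\beta\Big).
\]
Expanding, we find
\begin{align*}
S^2-\Lambda^2|Kp+W'\theta|^2&=u^2\big[2\Lambda^2K(M+\alpha)+(\beta-s\alpha)^2-\Lambda^2\alpha^2\big]\\
&=u^2\big[(1-\gamma)(s\alpha)^2+2B_1\,s\alpha\beta+B_2\,\beta^2\big],
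\end{align*}
where
\[
B_1=\frac{dP}{2(1+z)}+\frac{4\gamma}3-1,\qquad B_2=1-\frac{d^2Pz}{2(1+z)^2}+\frac{8\gamma^2z}{9P}.
\]
This quadratic form is nonnegative if $(1-\gamma)B_2-B_1^2\ge0$. If $d\ne3$, then
\[
B_2-B_1^2=\frac{dP}{2(1+z)^2}\Big(2-(d-2)z-\frac{d\Lambda^2}3\Big)\ge0,
\]
because $z\le\Lambda^2=3/(2d-3)$. If $d=3$, then $P=1-z/6\le1$ and $B_1=\frac{10-11z}{12(1+z)}$. Bounding the last term of $B_2$ below by $z/18$, we get
\[
\tfrac34B_2-B_1^2\ge\frac{8-44z+80z^2+6z^3}{144(1+z)^2}>0,
\]
since $44^2<4\cdot8\cdot80$.

It remains to check the sign of $S$, which is a continuous function of $(a,s)\in[-\Lambda,\Lambda]^2$. It is positive when $s=a$. Suppose it vanishes at a point with $|a|<\Lambda$. There
\[
(aK+W')^2+(\Lambda^2-a^2)K^2=|Kp+W'\theta|^2=0,
\]
so $K=W'=0$. Then $W=0$, so $s=a$ and $K=w(s)>0$, a contradiction. By connectedness $S\ge0$ everywhere.
\end{proof}

\subsection{The threshold in two dimensions}

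\begin{proposition}\label{p:2D}
Part (3) of Theorem \ref{t:sharp} holds.
\end{proposition}

\begin{proof}
Let $d=2$. Since $\Lambda_2=\sqrt3$, we need only consider $\ell=\tan\alpha$ with $\pi/3\le\alpha<\pi/2$. The two half-lines in $I_\ell$ are exchanged by $g(h)\mapsto-g(-h)$, so we study $h>0$. Put $G=\ell g$ and $s=G/h$. Then $\ell-G'=\ell-s-hs'$, and $\ell-s=o(h)$ at $0$ because $D[g]<\infty$. Integrating by parts, as in \cite{CG09},
\[
J:=\int_0^\infty(\ell-G')K(s,\ell)\frac{dh}{h^2}=\int_0^\infty\mathcal F(s)\frac{dh}{h^2},\qquad \mathcal F(s)=\frac{2(\ell-s)(1+\ell s)}{(1+s^2)^2}.
\]
For $s=\tan\phi$ we have $\mathcal F\cos^2\alpha=\cos^2\phi\,\sin2(\alpha-\phi)$, whose $\phi$-derivative is $-2\cos\phi\cos(2\alpha-3\phi)$. Let $s_0=-1/\ell$ and $s_*=\tan(2\alpha/3-\pi/2)$, so that $-\ell<s_*<s_0$. Then $\mathcal F$ decreases on $[-\ell,s_*]$, increases on $[s_*,s_0]$, and is nonnegative on $[s_0,\ell]$.

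If $s$ never reaches $s_0$, then $J\ge0$. Otherwise let $h_0$ be the first point where it does, and put $H=h_0(\ell+s_0)$. The function $h(\ell+s)=\ell h+G$ is nondecreasing. For $h<h_0$ this gives $-s'\le(\ell+s)/h\le H/h^2$. For $h>h_0$ it gives $s\ge H/h-\ell$, and hence $\mathcal F(s)\ge\mathcal F(\max(s_*,H/h-\ell))$. Therefore
\[
HJ\ge\Gamma:=\int_{s_*}^\ell\mathcal F(s)\,ds+(\ell+s_*)\mathcal F(s_*).
\]
Equality holds for $G=\min(\ell h,\max(2\ell-\ell h,s_*h))$, which we extend by $\ell h$ for $h<0$. So $\ell$ is admissible exactly when $\Gamma\ge0$. With $\beta=\alpha/3$ and $z=4\sin^2\beta\in(0,1)$,
\[
\Gamma\cos^2\alpha=\cos^2\beta+\frac{\cos5\beta\,\sin^22\beta}{\cos3\beta}=\cos^2\beta\;\frac{z^3-3z^2+1}{1-z}.
\]
The cubic decreases on $(0,1)$ and vanishes at $z=1-2\sin(\pi/18)$. This gives the value of $L_2$.

For $d\ge3$, note that $\mathcal K_\ell=-\partial_z(vQ^{-d/2})$ in the notation of \eqref{e:calK}. Its integral over $y\in\R^{d-2}$ is thus a positive multiple of the two-dimensional kernel. Viewing the extremal profile as a function of $h_1$ alone, we see that no $\ell>L_2$ is admissible.
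\end{proof}

\section{Finding a flat scale}\label{s:flat}

In this section $L<L_d$. We first make Proposition \ref{p:coercive} tolerate a variable bound on the gradient.

\begin{lemma}\label{l:robust}
Let $g$ be $L$-Lipschitz with $g(0)=0$, and let $\ell\in[0,L]$. Suppose that $|\nabla g|\le\psi$, that $|\psi(h)-\ell|\le\sigma|h|^{1/2}$, and that $D=\int(\psi-\partial_1g)|h|^{-d}dh<\infty$. Then
\begin{gather}
|g(h)-\ell h_1|\le C|h|\big((D+\sigma^2)|h|\big)^{1/d},\label{e:morrey}\\
\int(\psi-\partial_1g)\,K\Big(\frac g{|h|},\ell\theta_1\Big)\frac{dh}{|h|^d}\ge cD-C\sigma^2.\label{e:robust}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\nabla g-\ell e_1|^2\le2\ell(\psi-\partial_1g)+(\psi-\ell)^2$. As $d\ge2$ and $\nabla g$ is bounded, the mean of $|\nabla g-\ell e_1|^d$ over $B_r$ is at most $C(D+\sigma^2)r$. Since $d>n$, Morrey's inequality gives \eqref{e:morrey}.

Let $2c=\min(c_0,w(L)/2)$. Since $K$ is bounded, it suffices to show that the integral in \eqref{e:robust} is at least $cD$ when $\sigma^2/D$ is small enough. Under $g\mapsto g(\lambda\,\cdot)/\lambda$, this integral, $D$ and $\sigma^2$ are all multiplied by $\lambda$. So if the claim fails, there is a sequence with $D_j=1$, $\sigma_j\to0$, and integrals less than $c$.

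Along a subsequence, $\ell_j\to\ell$, $g_j\to g$ locally uniformly, and $\nabla g_j\to\nabla g$ weakly-$*$. The limit satisfies $|\nabla g|\le\ell$ and $\int(\ell-\partial_1g)|h|^{-d}\le1$. By \eqref{e:morrey}, the kernels $K_j$ are at least $2c$ on a fixed ball around $0$. The integrals of $(\psi_j-\partial_1g_j)(K_j-2c)|h|^{-d}$ converge on annuli, and their tails are uniformly small. Hence
\[
\liminf_j\int(\psi_j-\partial_1g_j)(K_j-2c)\frac{dh}{|h|^d}\ge\int(\ell-\partial_1g)(K-2c)\frac{dh}{|h|^d}\ge0
\]
by Proposition \ref{p:coercive}. This is a contradiction.
\end{proof}

We measure flatness at time $t$, point $z$ and scale $r$ by
\[
\E(t,z,r)=r^{-1}\inf_{A\text{ affine}}\|f(t,z+r\,\cdot)-A\|_{(3/2)} .
\]
It is at most $L$. It changes by a bounded factor if $r$ does, or if $z$ moves by $O(r)$.

Let $f$ be regular on $[-1,0]$, and let $x_0\in\R^n$. The field $b_{|t|}(t,x)$ is bounded and continuous, so there is a curve with
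\begin{equation}\label{e:curve}
\dot X(t)=b_{|t|}(t,X(t)),\qquad X(0)=x_0 .
\end{equation}

\begin{proposition}\label{p:flat}
For every $\eps>0$ there is $\tau=\tau(\eps,L,d)>0$ with the following property. If $f$ is regular on $[-1,0]$ with slope at most $L$, then $\E(t,X(t),|t|)\le\eps$ for some $t\in[-1,-\tau]$.
\end{proposition}

\begin{proof}
Let $\chi(\xi)=\jb{\xi}^{1/2}$, let $\sigma\in(0,1)$ be small, and set
\[
m(t)=\max_{x\in\R^n,\ |e|=1}\big(f_e(t,x)-\sigma\chi(\xi)\big),\qquad\xi=\frac{x-X(t)}{|t|}.
\]
This function is locally Lipschitz on $[-1,0)$, with values in $[-\sigma,L]$. To compute $|t|m'(t)$, we rescale so that $|t|=1$. At a maximizer, $\nabla f(x)=\ell e$ with $\ell\in[0,L]$, and $\nabla f_e(x)=\sigma\nabla\chi(\xi)$. Moreover
\[
|\nabla f(x+h)|\le\psi(h):=\ell+\sigma\,\delta_h\chi(\xi).
\]
After a rotation, Lemma \ref{l:robust} applies to $g(h)=\delta_hf(x)$. Here $D$ is finite because $\psi(h)-f_e(x+h)=O(|h|^2)$. By \eqref{e:lin} and \eqref{e:curve},
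\begin{align*}
m'={}&-\int\big(\psi(h)-f_e(x+h)\big)K\frac{dh}{|h|^d}
+\sigma\int\big(K\,\delta_h\chi-\mathbf 1_{|h|<1}\,w\,h\cdot\nabla\chi\big)\frac{dh}{|h|^d}\\
&-\sigma\nabla\chi\cdot\big(b_1(x)-b_1(X)\big)-\sigma\,\xi\cdot\nabla\chi .
\end{align*}
The first term is at most $-cD+C\sigma^2$. In the second we use $|\delta_h\chi|\le|h|^{1/2}$, $|D^2\chi|\le C$, and
\[
|K-w|\le C|s-a|\le C((D+\sigma^2)|h|)^{1/d},
\]
which bound it by $C\sigma(1+D)$. By \eqref{e:drift}, the third is at most $C\sigma\jb{\xi}^{-1/2}\log(1+|\xi|)\le C\sigma$. Finally, $\xi\cdot\nabla\chi\ge(\chi-1)/2$. For small $\sigma$, undoing the scaling, we obtain
\[
|t|\,m'(t)\le-cD-\tfrac12\sigma\chi(\xi)+C\sigma ,
\]
where $D$ still refers to the rescaled function.

Take $\tau=e^{-(L+1)/\sigma}$. Since $m$ stays in $[-\sigma,L]$, there is $t\in[-1,-\tau]$ with $|t|m'(t)\ge-\sigma$. At this time $D\le C\sigma$ and $|\xi|\le C$. By \eqref{e:morrey}, $\E(t,x,|t|)\le C\sigma^{1/d}$, and hence $\E(t,X(t),|t|)\le C\sigma^{1/d}$.
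\end{proof}

\section{Improvement of flatness}\label{s:improve}

The two lemmas of this section hold for every finite slope bound $L$. Let $f$ be a classical solution on $[0,1]$, and let
\[
\dot Z=b_1(t,Z),\qquad Z(0)=z.
\]
Compute $k$ and $b_1$ in the moving frame, that is, from $\tilde f(t,x)=f(t,x+Z(t))$. Put $\beta(t,x)=b_1(t,x)-b_1(t,0)$. For any affine function $A$, the equation shows that $u=\tilde f-A-\kappa(t)$ solves $\partial_tu=\mathcal Mu$, for a suitable $\kappa$ with $\kappa(0)=0$. Here
\begin{gather*}
\mathcal Mu=\int_{|h|<1}(\delta_hu-h\cdot\nabla u)\,k\,dh+Tu-\beta\cdot\nabla u,\\
Tu(x)=\int_{|h|>1}\big(\delta_hu(x)\,k(x,h)-\delta_hu(0)\,k(0,h)\big)\,dh .
\end{gather*}
We regard $\mathcal M$ as a linear operator.

\begin{lemma}\label{l:weighted}
Let $\nu\in\{3/2,7/4\}$. Let $u$ have the regularity of a classical solution and satisfy $\partial_tu=\mathcal Mu+F$ on $(t_1,1]$, where $t_1\ge0$. Then
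\[
\sup_t\|u(t)\|_{(\nu)}\le C\big(\|u(t_1)\|_{(\nu)}+\sup_t\|F(t)\|_{(\nu)}\big).
\]
In particular,
\begin{equation}\label{e:persist}
\E(t,Z(t),1)\le C\,\E(0,z,1)\qquad(0\le t\le1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat k(x,y)=\mathbf 1_{|x-y|>1}k(x,y-x)$. Since $u$ is Lipschitz, we may substitute $y=x+h$ and obtain
\[
Tu(x)=\int u(y)\big(\hat k(x,y)-\hat k(0,y)\big)dy-u(x)\int\hat k(x,y)\,dy+u(0)\int\hat k(0,y)\,dy .
\]
For $|y|>2\jb x$ we have $|\hat k(x,y)-\hat k(0,y)|\le C|x||y|^{-d-1}$. As $\nu<2$, it follows that
\begin{equation}\label{e:T}
\|Tu\|_{(\nu)}\le C\|u\|_{(\nu)} .
\end{equation}
The supremum $m(t)=\|u(t)\|_{(\nu)}$ is attained, because $\nu>1$. At a maximizer, $m\jb x^\nu$ touches $u$ or $-u$ from above, say $u$. There the first term of $\mathcal Mu$ is at most $Cm$, and $|\beta\cdot\nabla u|\le Cm\jb x^\nu$ by \eqref{e:drift}. So $m'\le Cm+\|F\|_{(\nu)}$, and Gronwall's inequality applies.
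\end{proof}

\begin{lemma}\label{l:improve}
Given $L$ and $M$, there is $C_1$ with the following property. For every $\vartheta\in(0,1/2)$ there is $\eps_0>0$ such that $\E(0,z,1)\le\eps_0$ implies
\[
\E(t,z',\vartheta)\le C_1\vartheta^{1/2}\,\E(0,z,1)\qquad\text{for }\tfrac12\le t\le1,\quad|z'-Z(t)|\le M .
\]
\end{lemma}

\begin{proof}
If $\E(0,z,1)=0$, use \eqref{e:persist}. Otherwise it suffices to take solutions $f_j$ with $\eps_j=2\E(0,z_j,1)\to0$, and to prove the conclusion for large $j$ along a subsequence.

Choose affine $A_j$ with $\|\tilde f_j(0)-A_j\|_{(3/2)}\le\eps_j$, and put $u_j=(\tilde f_j-A_j-\kappa_j)/\eps_j$. By Lemma \ref{l:weighted}, $\|u_j(t)\|_{(3/2)}\le C$ on $[0,1]$. We may assume $\nabla A_j\to p$. Then
\[
k_j(t,x,h)\to k_0(h)=(|h|^2+(p\cdot h)^2)^{-d/2}
\]
uniformly in $t$, and locally uniformly in $x$ and $h\ne0$. Also $\beta_j\to0$ locally uniformly, by dominated convergence, since $|k_j(x,h)-k_j(0,h)|\le C|x||h|^{-d-1}$.

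\emph{Step 1: compactness at time $1/4$.} Fix $\sigma,\eta\in(0,1)$ and $0<\rho'<\rho<1/2$. Let
\[
\Theta_j(t)=\max_{x,y}\Big(u_j(t,x)-u_j(t,y)-\frac{|x-y|^2}{\eta^2}-\sigma(|x|^2+|y|^2)\Big).
\]
At a maximizer we have $|x|+|y|+\Theta_j\le C_\sigma$, $|x-y|\le C_\sigma\eta$, and $u_j(x)-u_j(y)\ge\Theta_j\ge0$. The gradients of $u_j$ at $x$ and $y$ are bounded independently of $j$. We estimate $\mathcal M_ju_j(x)-\mathcal M_ju_j(y)$.

By \eqref{e:T}, the terms with $T$ and $\beta_j$ contribute at most $C_\sigma+o(1)$ as $j\to\infty$. By maximality, the range $|h|<\rho'$ contributes at most $C\rho'\eta^{-2}$. For $\rho'<|h|<1$ we replace $k_j$ by $k_0$, with an error $o(1)$. The gradient terms then vanish, because $k_0$ is even. Maximality gives
\[
\delta_hu_j(x)-\delta_hu_j(y)\le2\sigma\big((x+y)\cdot h+|h|^2\big),
\]
so the range $\rho'<|h|<\rho$ contributes at most $C$. The kernel $J=k_0\mathbf 1_{\rho<|h|<1}$ has bounded variation, so the remaining range contributes
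\[
-\big(u_j(x)-u_j(y)\big)\int J+\int u_j(\xi)\big(J(\xi-x)-J(\xi-y)\big)d\xi\le-\frac c\rho\,\Theta_j+C_{\sigma,\rho}\,\eta .
\]
Altogether,
\[
\Theta_j'\le-\frac c\rho\,\Theta_j+C_\sigma+C_{\sigma,\rho}\,\eta+C\rho'\eta^{-2}+o(1).
\]
Given $\sigma$, choose $\rho$, then $\eta$, then $\rho'$ small, so that $\limsup_j\Theta_j(1/4)\le\sigma$. Then for $x,y\in B_R$ with $|x-y|\le\eta\sqrt\sigma$ and large $j$, we have $|u_j(\frac14,x)-u_j(\frac14,y)|\le\sigma(3+2R^2)$. By Arzel\`a--Ascoli, a subsequence of $u_j(1/4)$ converges locally uniformly, and hence in $\|\cdot\|_{(7/4)}$. The limit $u_*$ is continuous, with $\|u_*\|_{(3/2)}\le C$.

\emph{Step 2: comparison with the linear flow.} Choose $v_0\in C_c^\infty$ with $\|v_0\|_{(3/2)}\le C$ and $\|v_0-u_*\|_{(7/4)}\le\vartheta^{3/2}$. Solve
\[
\partial_tv=\mathrm{p.v.}\int\delta_hv\,k_0\,dh,\qquad v(1/4)=v_0 .
\]
After a linear change of variables this is the Poisson semigroup. For times between $1/4$ and $3/4$, the Hessian of the Poisson kernel is $O(\jb x^{-n-3})$. Thus $|D^2v|\le C$ on $[1/2,1]\times B_{M+1}$, with $C$ independent of $\vartheta$.

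Subtract from $v$ a function of time, vanishing at $t=1/4$, so that $\partial_tv=\mathcal M_0v$. Here $\mathcal M_0$ has kernel $k_0$ and $\beta=0$. The error $(\mathcal M_j-\mathcal M_0)v$ tends to $0$ locally uniformly and is bounded by $C_v\log(2+|x|)$. So it tends to $0$ in $\|\cdot\|_{(7/4)}$. For large $j$, Lemma \ref{l:weighted} gives $\|u_j(t)-v(t)\|_{(7/4)}\le C\vartheta^{3/2}$ on $[1/4,1]$.

Let $t\ge1/2$ and $|y|\le M$, and let $A$ be the first-order Taylor polynomial of $v(t,y+\cdot)$ at $0$. For $|x|\le1$ we get
\[
|u_j(t,y+x)-A(x)|\le C(\vartheta^{3/2}+|x|^2).
\]
In particular $A$ is bounded on $B_1$, so for $|x|\ge1$ the left side is at most $C|x|^{3/2}$. In both cases it is at most $C\vartheta^{3/2}\jb{x/\vartheta}^{3/2}$. Hence $\E(t,Z(t)+y,\vartheta)\le C\eps_j\vartheta^{1/2}$, with $C$ depending only on $L$, $M$ and $d$.
\end{proof}

\begin{proposition}\label{p:holder}
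A regular solution on $[0,T]$ with slope at most $L<L_d$ satisfies $[\nabla f(t)]_{C^{1/4}}\le Ct^{-1/4}$.
\end{proposition}

\begin{proof}
By scaling, we may work on $[-1,0]$ and estimate $f(0)$. Fix $x_0$, and let $X$ be as in \eqref{e:curve}. For $r\le1$, let $Z$ be the integral curve of $b_r$ with $Z(-r)=X(-r)$. By \eqref{e:drift},
\[
|\dot X-\dot Z|\le C\log(r/|t|)+C|X-Z|/r\qquad\text{on }[-r,0).
\]
So $|X-Z|\le Mr$ on $[-r,0]$, with $M=M(L,d)$. Apply Lemma \ref{l:improve} with this $M$ and with $\vartheta$ so small that $C_1\vartheta^{1/4}\le1$. Proposition \ref{p:flat} gives $r_0\in[\tau,1]$ with $\E(-r_0,X(-r_0),r_0)\le\eps_0$.

Let $r_i=\vartheta^ir_0$. Using the rescaled lemma on $[-r_i,0]$, we obtain by induction
\[
\E(-r_i,X(-r_i),r_i)\le\eps_0\vartheta^{i/4},\qquad \E(0,x_0,r_{i+1})\le\eps_0\vartheta^{(i+1)/4}.
\]
Hence $\E(0,x_0,r)\le Cr^{1/4}$ for all $r\le1$ and all $x_0$. Campanato's criterion gives the result.
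\end{proof}

\section{Higher regularity}\label{s:higher}

In this section a subscript $j$ on $s$ or $s-a$ denotes $j$ derivatives in $x$. Differentiating \eqref{e:muskat} $m$ times, we see that $g=D^mf$ satisfies
\begin{equation}\label{e:Dm}
\partial_tg=\mathrm{p.v.}\int(\delta_hg-h\cdot\nabla g)\,k\,dh+\sum\int(s-a)_j\,w^{(i)}(s)\,s_{j_1}\cdots s_{j_i}\frac{dh}{|h|^n}.
\end{equation}
The sum is finite, and its terms have $i\ge1$, $j_1,\dots,j_i\ge1$ and $j+j_1+\dots+j_i=m$.

\begin{proposition}\label{p:higher}
A regular solution on $[0,T]$ with slope at most $L<L_d$ satisfies $\|D^mf(t)\|_\infty\le C_mt^{1-m}$ for all $m\ge2$.
\end{proposition}

\begin{proof}
Let $\alpha=1/4$. By scaling we may take $t=1$, and by Proposition \ref{p:holder} we have $[\nabla f]_{C^\alpha}\le C$ on $[1/2,1]$. Let $M(t)=\max|g|$, with the Euclidean norm on tensors. Suppose $M$ is large, and define $\rho<1$ by $M=\rho^{1+\alpha-m}$. By interpolation, $\|D^jf\|_\infty\le C\rho^{1+\alpha-j}$ for $2\le j\le m$.

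At a maximizer put $\mathcal D=\int|\delta_hg|^2|h|^{-d}dh$. By the divergence theorem, the mean of $g$ over a ball of radius $R\rho$, $R\ge1$, has norm at most $CMR^{\alpha-1}$. Taking $R$ to be a large constant gives
\begin{equation}\label{e:lower}
\mathcal D\ge cM^2/\rho .
\end{equation}

The first integral in \eqref{e:Dm} and the term with $j_1=m$ add up to $\mathcal L_fg$. At the maximizer, $\nabla|g|^2=0$ and $g\cdot\delta_hg\le-|\delta_hg|^2/2$. Also $K\ge c$ for $|h|\le c$. Hence $g\cdot\mathcal L_fg\le-c\mathcal D+CM^2$.

In the other terms all indices are at most $m-1$, and
\begin{align*}
|s_j|&\le C\rho^{\alpha-j}\min\big(1,(\rho/|h|)^{1-\alpha}\big)&&(1\le j\le m-1),\\
|(s-a)_j|&\le C\rho^{\alpha-j}(|h|/\rho)^\alpha&&(j\le m-1,\ |h|>\rho),\\
|(s-a)_j|&\le C\rho^{\alpha-j}\,|h|/\rho&&(j\le m-2,\ |h|<\rho).
\end{align*}
These bounds contribute at most $C\rho^{2\alpha-m}=CM\rho^{\alpha-1}$ in total. The one case left is $j=m-1$ with $r=|h|<\rho$. There
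\[
|(s-a)_{m-1}|\le\frac Cr\int_0^r|\delta_{r'\theta}g|\,dr'\le Cr^{1/2}\Big(\int_0^\infty|\delta_{r'\theta}g|^2\frac{dr'}{r'^2}\Big)^{1/2},
\]
so this term is at most $C\rho^{\alpha-1/2}\mathcal D^{1/2}$. By \eqref{e:lower},
\[
MM'\le-c\mathcal D+CM^2\rho^{\alpha-1}+CM\rho^{\alpha-1/2}\mathcal D^{1/2}\le(-c+C\rho^\alpha)\mathcal D .
\]
Thus $M'\le-cM^{1+1/(m-1-\alpha)}$ whenever $M$ exceeds a constant. This bounds $M(1)$.
\end{proof}

We use the following local theory \cite{NP}; see also \cite{CG07,MP}. Let $m>1+n/2$ and $f_0\in H^m(\R^n)$. Then \eqref{e:muskat} has a unique solution in $L^\infty_tH^m\cap L^2_tH^{m+1/2}$ on some interval $[0,T]$. The time $T$ and the norm of the solution are controlled by $\|f_0\|_{H^m}$. (The Rayleigh--Taylor condition is automatic for equal viscosities.)

\begin{lemma}\label{l:local}
Every $f_0\in C_c^\infty(\R^n)$ generates a regular solution on a maximal time interval. If $\|\nabla f_0\|_\infty<L_d$, this interval is $[0,\infty)$.
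\end{lemma}

\begin{proof}
Let $m$ be large. In this proof constants depend on $\|\nabla f\|_{C^{m/2+2}}$. Pair \eqref{e:Dm} with $g$ in $L^2$. Since $k(x,h)=k(x+h,-h)$, the first integral gives
\[
-\frac12\iint|\delta_hg|^2k\,dh\,dx+\frac12\int|g|^2\operatorname{div}b_0\,dx\le-c\|g\|^2_{\dot H^{1/2}}+C\|g\|_{L^2}^2 .
\]
Here $\nabla b_0=\mathrm{p.v.}\int h\,w'(s)s_1|h|^{-d}dh$ is bounded, by symmetry near $h=0$ and because $s_1=O(1/|h|)$.

In each remaining product, put a factor of highest index in $L^2_x$, using
\[
\|(s-a)_j\|_{L^2}\le C\min(|h|^{1/4},1)\|f\|_{H^{m+1/4}},\qquad\|s_j\|_{L^2}\le C\min(|h|^{-3/4},|h|^{-1})\|f\|_{H^{m+1/4}},
\]
for $j\le m-1$ and $j\le m$ respectively. The other factors have index at most $m/2$, and satisfy $|(s-a)_j|\le C\min(|h|,1)$ and $|s_j|\le C\min(1,|h|^{-1})$. So the sum in \eqref{e:Dm} has $L^2$ norm at most $C\|f\|_{H^{m+1/4}}$. Adding the estimate for $m=0$ and interpolating, we get
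\[
\frac d{dt}\|f\|_{H^m}^2\le C\|f\|_{H^m}^2 .
\]
For large $m$ the constant is controlled by $\|f\|_{H^{m-1}}$. Hence the maximal existence time in $H^m$ is the same for all large $m$, and the solution is regular. The estimate also shows that the solution continues as long as its derivatives stay bounded. If $\|\nabla f_0\|_\infty<L_d$, they do, by Corollary \ref{c:max} and Proposition \ref{p:higher}.
\end{proof}

\section{Stability}\label{s:stab}

We begin with a rough estimate that is valid for any slope.

\begin{lemma}\label{l:diff}
For every $L$ there are $\eps_1,C_0>0$ with the following property. Let $f,g$ be classical solutions with the same normalization and slopes at most $L$. Assume that $f(0)-g(0)$ is bounded, and that $\|D^2f(t)\|_\infty+\|D^2g(t)\|_\infty\le A/t$ on $(0,T]$ for some $A$. Let $\rho:(0,T]\to(0,1]$ have integrable logarithm, and suppose that
\[
|\delta_h\nabla f(t)|+|\delta_h\nabla g(t)|\le\eps_1\qquad\text{for }|h|\le\rho(t).
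\]
Then $y(t)=\|f(t)-g(t)\|_\infty$ is bounded on $[0,T]$, and
\begin{equation}\label{e:diff}
y(t)\le y(0)+C_0\int_0^t\log\Big(1+\frac{y(t')}{\rho(t')}\Big)dt' .
\end{equation}
\end{lemma}

\begin{proof}
The difference $\varphi=g-f$ satisfies
\[
\partial_t\varphi=\mathrm{p.v.}\int\bar K\,\delta_h\varphi\,\frac{dh}{|h|^d}-(\nabla\varphi,0)\cdot V[g],\qquad\bar K=\int_0^1K\big(s_f+\lambda(s_g-s_f),a_f\big)\,d\lambda ,
\]
where subscripts indicate which function defines $s$ and $a$. Let $\chi=\jb{\sigma x}^{3/4}$ with $\sigma$ small, and let $m(t)=\max|\varphi|/\chi$. Below, $C'$ may depend on $f$, $g$ and $T$, but not on $\sigma$. Since $\|\varphi\|_{(1/2)}\le C'$, we have $m\le C'\sigma^{-1/2}$.

At a maximizer, say with $\varphi=m\chi$, we have $|\nabla\varphi|\le C'\sigma^{1/2}$. If $\eps_1$ and $\sigma$ are small, it follows that $\bar K\ge0$ for $|h|\le\rho$. In that range we use $\delta_h\varphi\le m\,\delta_h\chi$, together with
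\[
|\bar K(h)-\bar K(-h)|\le C\min(1,A|h|/t).
\]
Its contribution is at most $C'm\sigma\chi\log(2+1/t)$. For $|h|>\rho$ we use $|\delta_h\varphi|\le C\min(|h|,m\chi\jb{\sigma h}^{3/4})$, which gives
\[
C\log(1+m\chi/\rho)+Cm\sigma\chi\le C_0\chi\log(1+m/\rho)+Cm\sigma\chi .
\]
By \eqref{e:V} and $|\nabla\chi|\le\sigma\chi/\jb{\sigma x}$, the drift term is at most $C'm\sigma\chi\log(2+1/(\sigma t))$. Therefore
\[
m'\le C_0\log(1+m/\rho)+C'\sigma^{1/2}\log\big(2+1/(\sigma t)\big).
\]
As $\log(1+m/\rho)\le m+\log(1/\rho)$, Gronwall's inequality bounds $m$ uniformly in $\sigma$. Now integrate and let $\sigma\to0$, so that $m\uparrow y$.
\end{proof}

Two consequences will be used. If the second derivatives are bounded on $[0,T]$, we can take $\rho$ constant and get
\begin{equation}\label{e:gron}
y(t)\le e^{C't}y(0).
\end{equation}
If instead $y(0)=0$, we can take $\rho=\min(1,\eps_1t/A)$ and get
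\begin{equation}\label{e:sqrt}
y(t)\le C't\log(2+1/t)\le C't^{1/2}\qquad\text{on }[0,T].
\end{equation}

\begin{proposition}\label{p:unique}
Let $\nabla f_0$ be bounded and uniformly continuous. There is at most one classical solution with data $f_0$ such that $t\|D^2f(t)\|_\infty$ is bounded on bounded time intervals.
\end{proposition}

\begin{proof}
Let $f,g$ be two such solutions. Uniform continuity gives $\sup_z\E(0,z,r)\to0$ as $r\to0$. We apply \eqref{e:persist} at scale $r=t$, solving the equation for $Z$ backward from an arbitrary point. This gives $\sup_x\E(t,x,t)\to0$ as $t\to0$, for both solutions. Interpolating with the bound on the second derivatives, we get
\[
\sup_{|h|\le4C_0t}\big(\|\delta_h\nabla f(t)\|_\infty+\|\delta_h\nabla g(t)\|_\infty\big)\to0 .
\]
So Lemma \ref{l:diff} applies on some interval $(0,t_0]$ with $\rho=4C_0t$, and gives $y(t)\le\frac14\int_0^ty(t')\,dt'/t'$. The number $Y=\sup_{t\le t_0}t^{-1/2}y(t)$ is finite by \eqref{e:sqrt}, and satisfies $Y\le Y/2$. Thus $f=g$ up to time $t_0$, and afterwards by \eqref{e:gron}.
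\end{proof}

Below $\Lambda_d$ the constant in \eqref{e:gron} can be made independent of the smoothness.

\begin{proposition}\label{p:stab}
If $f_0,g_0\in C_c^\infty$ have slopes at most $L<\Lambda_d$, then their regular solutions satisfy \eqref{e:stab}.
\end{proposition}

\begin{proof}
Assume $f_0\ne g_0$, and fix $T$. For $\lambda\in[0,1]$, let $f^\lambda$ be the regular solution with data $(1-\lambda)f_0+\lambda g_0$. By the local theory and Proposition \ref{p:higher}, the derivatives of $f^\lambda$ of each order are bounded on $[0,T]$, uniformly in $\lambda$. In this proof constants may depend on $f_0$, $g_0$ and $T$.

Let $z=f^{\lambda+\eps}-f^\lambda$. Then $\|z\|_\infty\le C\eps$ by \eqref{e:gron}, so $\|z\|_{C^2}\le C\eps^{3/4}$ by interpolation. The second variation of $(s-a)w(s)$ in the direction $z$ is bounded by $C\min(|h|,|h|^{-1})\|z\|_{C^2}^2$. Hence $\partial_tz=\mathcal L_{f^\lambda}z+O(\eps^{3/2})$.

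Choose $\Lambda'\in(L,\Lambda_d)$, and put
\[
B=\frac{\|f_0-g_0\|_\infty}{(\Lambda'^2-L^2)^{1/2}},\qquad F=\Big(\nabla f^\lambda,\frac z{\eps B}\Big)\in\R^{n+1}.
\]
Then $\partial_tF=\mathcal L_{f^\lambda}F+O(\eps^{1/2})$, and $\ell(t)=\max|F|$ satisfies $\ell(0)\le\Lambda'$. At a maximizer $x$ we have $\nabla|F|^2=0$. So with $p=F(x)$,
\[
p\cdot\mathcal L_{f^\lambda}F=-\int_{S^{n-1}}\int_0^\infty p\cdot\big(p-F(x+r\theta)\big)K(s,a)\,\frac{dr}{r^2}\,d\theta .
\]
By Lemma \ref{l:ray}, with $\theta$ viewed in $\R^{n+1}$, this is nonpositive as long as $\ell\le\Lambda_d$. Thus $\ell'\le C\eps^{1/2}$ as long as $\ell\le\Lambda_d$. For small $\eps$ it follows that $\ell\le\Lambda_d$ on $[0,T]$, and in particular $\|z\|_\infty\le\eps B\Lambda_d$. Sum over a fine partition of $[0,1]$, and let $\Lambda'\to\Lambda_d$.
\end{proof}

\section{Existence of solutions for all time}\label{s:exist}

\begin{proposition}\label{p:exist}
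If $\|\nabla f_0\|_\infty\le L<L_d$, there is a classical solution with data $f_0$ that is smooth for $t>0$ and satisfies \eqref{e:bounds}. Suppose also that $L<\Lambda_d$, that $\|\nabla g_0\|_\infty\le L$, and that $f_0-g_0$ is bounded. Then solutions with data $f_0$ and $g_0$ can be chosen so that \eqref{e:stab} holds as well.
\end{proposition}

\begin{proof}
After a change of frame we may assume $c_R=c_R[f_0]$. Let $f_0^j=\Pi_jf_0$, as in \eqref{e:Pi}. Take the global regular solution with data $f_0^j$, and pass to the frame moving with velocity $\lim_Rc_R[f_0^j]$. We obtain a solution $f^j$ of \eqref{e:ren} with normalization $c_R[f_0^j]$. It satisfies \eqref{e:bounds}, by Corollary \ref{c:max} and Proposition \ref{p:higher}. By \eqref{e:V} and Gronwall's inequality for $\|f^j(t)-f_0^j\|_{(1/2)}$,
\[
|\partial_tf^j(t,x)|\le C_T\big(\log(2+1/t)+\log(2+|x|)\big)\qquad(0<t\le T),
\]
uniformly in $j$. So a subsequence converges locally uniformly on $[0,\infty)\times\R^n$ to a function $f$, and all spatial derivatives converge locally uniformly for $t>0$.

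For $|h|>1$, the integrand of $V_R[f^j](x)-c_R[f_0^j]$ is bounded by $C_T(|x|+|h|^{1/2})|h|^{-d}$. For $|h|<1$ it is bounded by $C|h|^{1-n}/t$ after symmetrization. By dominated convergence, $f$ is a classical solution, and it satisfies \eqref{e:bounds}. Differentiating the equation repeatedly shows that all space-time derivatives exist for $t>0$. They grow at most like a power of $\log(2+|x|)$.

For the last claim, construct $g^j$ from $\Pi_jg_0$ in the same moving frame as $f^j$. Proposition \ref{p:stab} gives $\|f^j(t)-g^j(t)\|_\infty\le C_*\|f_0-g_0\|_\infty$. The preceding bounds therefore hold for $g^j$ too, and we pass to the limit along a common subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Parts (2) and (3) are Corollary \ref{c:max} and Proposition \ref{p:2D}. Existence in part (1) is Proposition \ref{p:exist}.

Let $g$ be any classical solution with slope less than $L_d$, and let $\tau>0$. Then $\nabla g(\tau)$ is Lipschitz, and $c_R$ is a normalization for $g(\tau)$. By Proposition \ref{p:unique}, $g(\tau+\cdot)$ coincides with any solution that Proposition \ref{p:exist} produces from $g(\tau)$. Hence $\|D^2g(t)\|_\infty\le C/(t-\tau)$, and letting $\tau\to0$ gives
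\begin{equation}\label{e:auto}
\|D^2g(t)\|_\infty\le C/t .
\end{equation}
If $\nabla f_0$ is uniformly continuous, uniqueness now follows from Proposition \ref{p:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\Lambda_d\le L_d$, existence follows from Proposition \ref{p:exist}. Let $f,g$ be two classical solutions with data $f_0$ and slopes less than $\Lambda_d$. Both satisfy \eqref{e:auto}, so \eqref{e:sqrt} gives $\|f(\tau)-g(\tau)\|_\infty\le C'\tau^{1/2}$ for $\tau\le1$. As in the previous proof, $f(\tau+\cdot)$ and $g(\tau+\cdot)$ coincide with the pair that Proposition \ref{p:exist} produces from $f(\tau)$ and $g(\tau)$. Hence
\[
\|f(t)-g(t)\|_\infty\le C\|f(\tau)-g(\tau)\|_\infty\le C'\tau^{1/2}\qquad(t\ge\tau),
\]
with constants independent of $\tau$. Letting $\tau\to0$ proves uniqueness. Then \eqref{e:stab} follows from Proposition \ref{p:exist}.

Finally, assume \eqref{e:growth}. The integrand of $V_R[f]$ differs from the odd function $(h,0)|h|^{-d}$ by at most $C|\delta_hf||h|^{-d}$. This shows that $c_R=0$ is a normalization for $f_0$. Applying \eqref{e:stab} to $f$ and its translates gives $\|\delta_hf(t)\|_\infty\le C_*\|\delta_hf_0\|_\infty$. Consequently
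\[
\|\partial_tf(t)\|_\infty\le C\Big(\log(2+1/t)+\int_1^\infty\frac{\Omega(R)}{R^2}\,dR\Big),
\]
and $f(t)\to f_0$ uniformly.
\end{proof}

\end{document}
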